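\documentclass[11pt,reqno]{amsart}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\Int}{Int}

\begin{document}

\title[Degree one symplectic domination]{Degree one symplectic domination and capping of weak fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every complex bordism class of positive even dimension, of any space, contains a closed symplectic manifold. In particular, a closed connected oriented manifold of even dimension receives a map of degree one from a closed symplectic manifold if and only if its fundamental class lifts to complex bordism. The proof realizes a manifold as the critical set of a $b$-contact form and replaces the negative side of the dividing set by a symplectic cap. We also show that, in every dimension, a weak symplectic filling embeds in a closed symplectic manifold that retracts onto it.
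\end{abstract}
\maketitle

\section{Introduction}

It is not known which closed manifolds of dimension at least six are symplectic. A more accessible question is which manifolds are \emph{dominated} by symplectic ones, that is, receive a map of non-zero degree from a closed symplectic manifold of the same dimension. In K\"ahler geometry there are strong obstructions: closed real hyperbolic manifolds of dimension at least four are not dominated by K\"ahler manifolds \cite{CT}. In contrast, Fine and Panov \cite{FP} proved that every closed oriented manifold of even dimension is dominated by a symplectic one. Their construction goes through hyperbolization and Donaldson submanifolds, and does not control the degree. It leaves open which degrees occur and, more generally, the symplectic version of Steenrod's problem: which integral homology classes of a space are images of fundamental classes of closed symplectic manifolds?

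In this article we solve this problem. A symplectic manifold is stably complex, so such a class must lie in the image of the Thom map $\mu\colon \MU_{2n}(K)\to H_{2n}(K;\Z)$ from complex bordism. There is no other obstruction.

\begin{thm}[Theorem \ref{thm:domination}]\label{thmA}
Let $n\geq 1$ and let $K$ be a path-connected space.
\begin{enumerate}
\item A class in $H_{2n}(K;\Z)$ is the image of the fundamental class of a closed connected symplectic manifold if and only if it lies in the image of $\mu$.
\item Every class in $\MU_{2n}(K)$ is represented by a closed, possibly disconnected, symplectic manifold.
\end{enumerate}
\end{thm}

Thus every closed connected stably complex manifold of even dimension is dominated with degree one. Since $\mu$ is rationally onto, the theorem contains the main result of \cite{FP}. In dimension six, degree one is possible exactly when $w_2$ has an integral lift (Corollary \ref{cor:six}). When $K$ is a point, the second item is a theorem of Milnor, which we use. We make no claim of novelty for Theorem \ref{thmA} in dimension four, where Gompf's symplectic sum \cite{Go} is available.

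Theorem \ref{thmA} is deduced from a result on symplectic caps. Every closed contact manifold has a cap, by Conway--Etnyre \cite{CoE} and Lazarev \cite{La}. We need caps over which a given map extends, and again bordism is the only obstruction.

\begin{thm}[Theorem \ref{thm:caps}]\label{thmB}
Let $(Y,\xi)$ be a closed contact manifold of dimension $2n-1\geq3$ and let $f\colon Y\to K$ be a continuous map. Then $f$ extends over some symplectic cap of $(Y,\xi)$ if and only if $[Y,f]=0$ in $\MU_{2n-1}(K)$.
\end{thm}

Eliashberg \cite{El} and Etnyre \cite{Et} proved that four-dimensional weak fillings embed in closed symplectic manifolds. For weak fillings in higher dimensions, as defined in \cite{MNW}, we know of no earlier proof. The point is that the class of the symplectic form has to extend over the cap, which Theorem \ref{thmB} guarantees.

\begin{thm}[Theorem \ref{thm:weak}]\label{thmC}
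Every weak symplectic filling embeds symplectically in a closed symplectic manifold of the same dimension that retracts onto it.
\end{thm}

For instance, every closed manifold is a Lagrangian retract of a closed symplectic manifold. Every finite complex is a homotopy retract of one, which complements Gompf's realization of all finitely presented groups \cite{Go}.

One step of our proof adapts an argument from the work of Cardona and Oms \cite{CO} on $b$-contact structures. They observed that the critical set of such a structure is always convex, and they produced $b$-contact germs along a hypersurface by combining an $h$-principle with the theorem of Honda and Huang \cite{HH,EP}. The dividing set cuts the critical set into two oppositely oriented symplectic regions. At the end of \cite[Section 4]{CO} they also remove the singularity of a $b$-contact manifold by exchanging its negative region for a positive one with the same boundary. We perform a similar exchange one dimension lower, on the critical set itself. If $M=R_+\cup_\Gamma R_-$ is the splitting and $C$ is a cap of $\Gamma$ that maps to $R_-$, then $R_+\cup C$ is symplectic and maps to $M$ with degree one. The cap is built by induction on the dimension of the target complex, and each step uses the same exchange.

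For closed manifolds, the splitting into Weinstein domains is due to Baykur \cite{Ba} in dimension four and to Breen \cite{Br} in general. Capping a contact manifold by way of a cobordism to a fillable one is the approach of \cite{CoE,La}. Section \ref{sec:closing} extends the embedding theorem of Lisca and Mati\'c \cite{LM} by means of Donaldson's method \cite{Do,Au}. The exponentially weighted section used there is inspired by Giroux and Pardon \cite{GP}.

\subsection*{Organization of the article}
Section \ref{sec:prel} collects the results that we quote. In Section \ref{sec:split} we split a manifold with contact boundary along a dividing set. In Section \ref{sec:closing} we cap Weinstein domains that are equipped with a map to a closed symplectic manifold. Theorems \ref{thmB} and \ref{thmC} are proved in Section \ref{sec:caps}, and Theorem \ref{thmA} in Section \ref{sec:dom}.

\section{Preliminaries}\label{sec:prel}

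\subsection{Symplectic manifolds with boundary}
Contact structures are cooriented. A boundary component of a symplectic manifold is \emph{convex} (respectively \emph{concave}) if a Liouville field defined near it points outwards (respectively inwards). A \emph{cap} of $(Y,\xi)$ is a compact symplectic manifold whose whole boundary is concave and equal to $(Y,\xi)$. A concave boundary can be glued to a contactomorphic convex one: multiply the form on the concave side by a large constant and insert a piece of symplectization.

We use the following facts from \cite{CE}. A Weinstein domain is Weinstein homotopic to a Stein domain, and also to a domain built from standard handles attached in order of increasing index. Such homotopies do not change the contact boundary. By Cieliebak's splitting theorem, a subcritical Weinstein domain of dimension $2j$ has the homotopy type of a Weinstein domain of dimension $2j-2$.

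\subsection{$b$-contact forms and plugs}
Let $W$ be a manifold of dimension $2n$ with a volume form $\Omega$. A one-form $\beta$ on $W$ determines a vector field $v$ and a function $h$ by
\[
\iota_v\Omega=n\,\beta\wedge(d\beta)^{n-1},\qquad h\,\Omega=(d\beta)^n .
\]
For $u\in C^\infty(W)$, the $b$-form $\alpha=u\frac{dz}{z}+\beta$ on $W\times\R$ satisfies
$\alpha\wedge(d\alpha)^n=\frac{dz}{z}\wedge(hu-v(u))\,\Omega$. It is therefore a positive $b$-contact form if and only if
\begin{equation}\label{eq:b}
hu-v(u)>0 .
\end{equation}
This is also Giroux's condition for $u\,dz+\beta$ to be contact. By \cite[Proposition 3.1]{CO}, every $b$-contact structure has this form near its critical set. The \emph{dividing set} is $\Gamma=\{u=0\}$.

Call $\beta$ \emph{admissible} if $h\neq0$ at the zeros of $\beta$ and $v\neq 0$ elsewhere. The restriction of a contact form to a hypersurface is admissible, and $v$ directs its characteristic foliation. Multiplying $\beta$ by a positive function preserves admissibility and multiplies $v$ by a positive function. The flow of $v$ preserves the cooriented kernel of $\beta$, which induces a contact structure on every transversal. A zero is \emph{positive} or \emph{negative} according to the sign of $h$. For hyperbolic zeros, the stable manifold of a positive zero and the unstable manifold of a negative zero have dimension at most $n$ \cite[Section 3.2]{EP}.

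We need the plug of Honda and Huang in the version of Eliashberg and Pancholi.

\begin{theorem}[{\cite[Proposition 4.1]{EP}}]\label{thm:plug}
Let $(D,\alpha_D)$ be the standard contact disk of dimension $2n-1$ and let $\sigma>0$. There is an admissible form on $D\times[0,1]$, equal to $\alpha_D$ near the boundary, such that:
\begin{enumerate}
\item its vector field is Morse--Smale and has a Morse Lyapunov function;
\item a trajectory entering at $(p,0)$ with $\operatorname{dist}(p,\partial D)>\sigma$ converges to a zero;
\item if a trajectory runs from $(p,0)$ to $(p',1)$, then $\operatorname{dist}(p,p')<\sigma$.
\end{enumerate}
\end{theorem}

\subsection{Complex bordism}
A closed contact manifold $Y^{2n-1}$ inherits a stable complex structure from its symplectization, so a map $f\colon Y\to K$ defines a class $[Y,f]\in\MU_{2n-1}(K)$. We write $\MU_*=\MU_*(\mathrm{pt})$. This ring vanishes in odd degrees.

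\begin{theorem}[Milnor, see {\cite[Chapter VII]{St}}]\label{thm:milnor}
For $i\geq1$, every class in $\MU_{2i}$ is represented by a smooth complex projective variety, not necessarily connected.
\end{theorem}

Quillen \cite[Theorem 5.1]{Q} proved that the reduced complex cobordism of a connected finite complex is generated, as a module, by classes of positive degree. By Poincar\'e duality, this gives the following.

\begin{theorem}[Quillen]\label{thm:quillen}
If $M$ is a closed connected stably complex manifold of dimension $2n$, then the kernel of $\mu\colon\MU_{2n}(M)\to H_{2n}(M;\Z)$ is $\sum_{i\geq1}\MU_{2i}\cdot\MU_{2n-2i}(M)$.
\end{theorem}

\section{Splitting along a dividing set}\label{sec:split}

The next statement is a relative version of the semi-local step in the proof of \cite[Theorem 6.1]{CO}. Steps 2 and 4 follow \cite{EP}. We give the details because of the boundary.

\begin{proposition}\label{prop:split}
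Let $W$ be a compact stably complex manifold of dimension $2n\geq4$ whose boundary $Y$, possibly empty, has a contact form $\alpha_Y$. Assume that on a collar $[0,1)\times Y$ the stable complex structure is that of $d(e^s\alpha_Y)$. Then $W$ is the critical set of a $b$-contact form on $W\times\R$. The complement of an open collar of its dividing set $\Gamma$ is a disjoint union $R_+\sqcup R_-$, where:
\begin{enumerate}
\item $R_+$ is a Liouville cobordism with concave boundary $(Y,\ker\alpha_Y)$ and convex boundary $\Gamma$;
\item $R_-$ is a Weinstein domain with convex boundary $\Gamma$, carrying the same contact structure;
\item the symplectic orientation agrees with that of $W$ on $R_+$ and is opposite to it on $R_-$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: an admissible form.} The map $SO(2n+1)/U(n)\to SO/U$ is an isomorphism on homotopy groups up to degree $2n$. Hence the stable complex structure comes from an almost contact structure on $W\times\R$ that is given by $dz+e^s\alpha_Y$ near $Y\times\R$. By the relative $h$-principle \cite[Theorem 1.1]{BEM}, this contact form extends to $W\times\R$. Let $\beta$ be its restriction to $W\times\{0\}$, and let $\Omega$ be a positive volume form. Then $v$ points inwards along $Y$. After a $C^\infty$-small perturbation of the hypersurface away from $Y$, all zeros of $v$ are hyperbolic.

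\emph{Step 2: a Lyapunov function.} Take a blocking collection as in \cite[Lemmas 2.5 and 3.3]{EP}. It consists of finitely many disjoint standard contact disks $D_j\subset\Int W$, transverse to $v$, such that every non-constant trajectory meets some $\Int D_j$. Thicken them to disjoint flow boxes $Q_j$ with entrance faces $D_j$.

Let $N$ be an open neighborhood of the zeros, disjoint from the boxes. We take it so small that it contains no entire non-constant trajectory, and that every half-trajectory in $N$ converges to a zero. As $W\setminus N$ is compact, there are $T>0$ and closed disks $D_j'\subset\Int D_j$ with the following property. The trajectory through any point of $W\setminus N$ meets some $\Int D_j'$ at a time in $(-T,T)$.

A \emph{$\sigma$-chain} is a path that follows $v$, except that it may jump by at most $\sigma$ in the exit face whenever it leaves a box. For small $\sigma$ we have:
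\begin{itemize}
\item[$(*)$] a $\sigma$-chain defined on $[-T,T]$ that lies in $W\setminus N$ at time $0$ meets some $D_j'$.
\end{itemize}
Indeed, such chains have a bounded number of jumps. As $\sigma\to0$ they subconverge to trajectories, and these cross some $\Int D'_j$ transversally.

Fix $\sigma$ satisfying $(*)$ and smaller than every $\operatorname{dist}(D_j',\partial D_j)$. On $Q_j$ we have $\beta=e^g\alpha_{D_j}$ for some function $g$. Replace $\alpha_{D_j}$ by the form of Theorem \ref{thm:plug}, and let $\hat v$ be the new vector field. A plug is Morse--Smale, so any broken trajectory crossing it is a limit of unbroken ones. It therefore enters outside $D_j'$ and is displaced by at most $\sigma$. Consequently, a possibly broken trajectory of $\hat v$ that crosses every box it enters determines a $\sigma$-chain avoiding all the $D_j'$.

Consider a forward half-trajectory of $\hat v$. If it ends up staying in a box, it converges to a zero. Otherwise $(*)$ shows that it eventually stays in $N$, and again it converges to a zero. The same holds backwards, unless the trajectory reaches $Y$.

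There is no cycle of trajectories connecting zeros either. Such a cycle cannot lie in a single box, so it crosses every box that it meets. It also contains a point of $W\setminus N$. Following it in both directions from that point gives a $\sigma$-chain defined for all times, which contradicts $(*)$.

We can thus order the zeros so that every connecting trajectory increases the order. The construction of \cite[Lemma 2.1]{EP}, started from a collar of $Y$, gives a Morse Lyapunov function $\phi$. It is constant and minimal on $Y$, and it has distinct critical values in the chosen order. We rename the new form $\beta$ and the new field $v$.

\emph{Step 3: ordering the zeros by sign.} Suppose that two consecutive critical values belong to a negative zero $p$ and, above it, a positive zero $q$. Let $S$ be a level between them. The unstable manifold of $p$ and the stable manifold of $q$ meet $S$ in spheres of dimension at most $n-1$, while $\dim S=2n-1$. Contact vector fields span $TS$, so by Sard's theorem a $C^\infty$-small contact isotopy of $S$ separates the two spheres. Let $H_t$ be its Hamiltonian, chosen to vanish near $t=0,1$.

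In flow coordinates $S\times[0,1]$ we have $\beta=e^g\alpha_S$. Replace it by the admissible form $e^g(\alpha_S-H_t\,dt)$. The new field is a positive multiple of the sum of $\partial_t$ and the contact field of $H_t$. So $\phi$ is still a Lyapunov function, and no trajectory runs from $p$ to $q$. We may then exchange $p$ and $q$ in the order. After finitely many exchanges and a shift of $\phi$, the positive zeros and $Y$ lie in $\{\phi<0\}$, and the negative zeros lie in $\{\phi>0\}$.

\emph{Step 4: the $b$-contact form.} For $u=-\phi\, e^{C\phi^2/2}$ we compute
\[
hu-v(u)=e^{C\phi^2/2}\bigl((1+C\phi^2)\,v(\phi)-h\phi\bigr).
\]
This is positive near the zeros of $v$ and near $\Gamma=\{\phi=0\}$, for every $C\geq0$. For large $C$ it is positive elsewhere too, so \eqref{eq:b} holds. On $\{\pm u>0\}$ the form $\lambda=\beta/|u|$ satisfies
\[
(d\lambda)^n=\pm|u|^{-n-1}(hu-v(u))\,\Omega,\qquad n\,\lambda\wedge(d\lambda)^{n-1}=|u|^{-n}\iota_v\Omega .
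\]
Thus $\lambda$ is a Liouville form whose Liouville field is a positive multiple of $\pm v$. For small $\delta>0$, set $R_+=\{\phi\leq-\delta\}$ and $R_-=\{\phi\geq\delta\}$. The flow of $v$ identifies the levels $\{\phi=\pm\delta\}$ with $\Gamma$ as contact manifolds, and $-\phi$ is a Weinstein function on $R_-$.
\end{proof}

\section{Closing up Weinstein domains}\label{sec:closing}

\begin{proposition}\label{prop:closing}
Let $R$ be a Weinstein domain, $X'$ a closed symplectic manifold of any dimension, and $g\colon R\to X'$ a continuous map. Then $g|_{\partial R}$ extends over some cap of $\partial R$.
\end{proposition}

Write $\dim R=2n$. We will find a closed symplectic submanifold of dimension $2n$, in a product of $X'$ with a projective manifold, that contains a copy of $R$. Perturbing and rescaling the form of $X'$, we assume that its class lies in $2\pi H^2(X';\Z)$. We also assume that $R=\{\varphi\leq c_0\}$ is a regular sublevel set in a slightly larger Stein domain $(A,i\partial\db\varphi)$, to which $g$ extends.

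\begin{lemma}\label{lem:model}
There are a closed symplectic manifold $(B,\omega)$ with a map to $X'$, a complex vector bundle $E\to B$, a line bundle $L\to B$ whose first Chern class lifts $[\omega]/2\pi$, and a Stein domain $U=\{\Phi\leq c_4\}\subset B$ of codimension zero, such that:
\begin{enumerate}
\item $\omega=i\partial\db\Phi$ on $U$, and $L|_U$ is smoothly trivial;
\item $E|_U$ has a holomorphic structure and a holomorphic section $f$ transverse to zero;
\item after rescaling $\varphi$, the zero set of $f$ is a copy of $\{\varphi\leq c_4\}\subset A$ with $c_4>c_0$, on which $\Phi=\varphi$ and the map to $X'$ is homotopic to $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a map from $A$ to the Grassmannian $G$ of $n$-planes in $\C^m$ that pulls back the tautological bundle $\gamma$ to $TA$. Set
\[
B_0=X'\times G\times\C P^N,\qquad B=B_0\times\T^{2m},\qquad E=TB_0\oplus\gamma^\perp .
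\]
Then $TB\cong\gamma\oplus E$. Give $B$ an integral product form $\omega/2\pi$, with line bundle $L$ restricting to $\mathcal O(1)$ on $\C P^N$. For large $N$ we can choose a map $A\to\C P^N$ such that the resulting map $\iota\colon A\to B$, with first component $g$ and constant last component, has $\iota^*L$ trivial.

We have $\iota^*[\omega]=0$ and $\iota^*TB\cong TA\oplus\iota^*E$, and the codimension is as large as we wish. By Gromov's $h$-principle for isosymplectic embeddings \cite[Theorem 12.1.1]{EM}, the map $\iota$ is homotopic to an isosymplectic embedding with symplectic normal bundle $\nu=\iota^*E$.

By the Oka--Grauert principle, $\nu$ is holomorphic over $\Int A$. Embed it holomorphically in a trivial bundle and give it the induced metric. On its total space, $\Phi(x,w)=\varphi(x)+|w|^2$ is strictly plurisubharmonic. Fix $c_4$ between $c_0$ and $\max\varphi$, and put $U=\{\Phi\leq c_4\}$. The symplectic neighborhood theorem embeds in $B$ a thin neighborhood of the part of the zero section lying in $U$.

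The Liouville form $\lambda=\frac i2(\db\Phi-\partial\Phi)$ is invariant under fiberwise rotation, and its value on the generator of the rotation is $|w|^2$. Hence the Liouville flow at time $-t$, which maps $U$ into itself, multiplies $|w|^2$ by $e^{-t}$. For large $t$ it takes $U$ into the thin neighborhood. This gives a symplectic embedding of $(U,e^{-t}i\partial\db\Phi)$ in $B$, homotopic to the projection to $A$ followed by $\iota$. Multiply $\Phi$, $\varphi$, $c_0$ and $c_4$ by $e^{-t}$. Finally, $E|_U$ is isomorphic to the pullback of $\nu$, and we let $f$ be its tautological section.
\end{proof}

Extend the complex structure of $U$ to an $\omega$-compatible almost complex structure on $B$. Give $E$ a unitary connection that is the Chern connection over $U$, and give $L$ a unitary connection of curvature $-i\omega$. For sections of $E\otimes L^k$, all norms and volumes refer to the metric $g_k$ associated with $k\omega$. Constants $C$ do not depend on $k$.

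By the theorem of Donaldson and Auroux \cite[Theorem 1]{Au}, there are $\eta>0$ and sections $s_k$ of $E\otimes L^k$, for all large $k$, with
\[
|s_k|+|\nabla s_k|\leq C,\qquad |\db s_k|+|\nabla\db s_k|\leq Ck^{-1/2},
\]
and such that $\nabla s_k$ has a right inverse of norm at most $\eta^{-1}$ wherever $|s_k|<\eta$. It follows that:
\begin{itemize}
\item[$(**)$] if $t_k-s_k$ tends to zero in $C^1$ on a subset of $B$, then for large $k$ the zero set of $t_k$ is transversally cut out and symplectic along that subset.
\end{itemize}
Fix $c_0<c_1<c_2<c_3<c_4$.

\begin{lemma}\label{lem:holomorphic}
There are sections $s_k'$ of $E\otimes L^k$, holomorphic on $\{\Phi\leq c_3\}$, with $\|s_k'-s_k\|_{C^1}\leq Ck^{-1/2}$.
\end{lemma}

\begin{proof}
We use a known weighted form of H\"ormander's estimate, see \cite{Del}. Let $r$ be the component of $s_k|_{\Int U}$ that is orthogonal to the holomorphic $L^2$ sections. Then $\db r=\db s_k$.

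Embed $B$ in a Euclidean space. For $x\in U$ and $\varepsilon>0$, let
\[
\psi(y)=\varepsilon\sqrt{1+k|y-x|^2}.
\]
The first and second derivatives of $\psi$ are bounded by $C\varepsilon$. For fixed $\varepsilon$, the integral $\int e^{-\psi}$ is bounded independently of $k$ and $x$.

Multiply the metric of $E\otimes L^k$ by $e^{\psi}$. In the new metric, $e^{-\psi}r$ is orthogonal to the holomorphic sections, so it is the solution of minimal norm of its own $\db$-equation. For small $\varepsilon$ and large $k$, the Nakano curvature of the new metric, twisted by the anticanonical bundle, is at least $\frac12k\omega$. H\"ormander's estimate \cite[Chapter VIII, Theorem 6.1]{Dem} therefore gives
\[
\int_U|r|^2e^{-\psi}\leq C\int_U|\db s_k-r\,\db\psi|^2e^{-\psi}
\leq C\int_U|\db s_k|^2e^{-\psi}+C\varepsilon^2\int_U|r|^2e^{-\psi},
\]
with $C$ also independent of $\varepsilon$. Fix $\varepsilon$ so small that the last term can be absorbed. Then the $L^2$ norm of $r$ on the unit $g_k$-ball around $x$ is $O(k^{-1/2})$.

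Interior elliptic estimates now give $|r|+|\nabla r|=O(k^{-1/2})$ on each compact subset of $\Int U$. Set $s_k'=s_k-\chi r$, where $\chi$ is a fixed cutoff supported in $\Int U$ and equal to $1$ near $\{\Phi\leq c_3\}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:closing}]
In a unitary trivialization over $U$, the connection of $L^k$ is $d-ik\lambda-ik\theta$, where $\theta$ is a closed real form. The torus $H^1(U;\R)/2\pi H^1(U;\Z)$ is compact. So a gauge transformation replaces $k\theta$ by a form $\theta_k$ lying in a bounded subset of a fixed finite-dimensional space of closed forms. Solve $\db a_k=\theta_k^{0,1}$ on $\Int U$, linearly in $\theta_k$. Then $e_k=e^{-k\Phi/2+ia_k}$ is a holomorphic frame of $L^k$, and on $\{\Phi\leq c_3\}$ it satisfies
\[
C^{-1}e^{-k\Phi/2}\leq|e_k|\leq Ce^{-k\Phi/2},\qquad|\nabla e_k|\leq C\sqrt k\,|e_k| .
\]

Let $\chi$ be a cutoff supported in $\{\Phi<c_3\}$ and equal to $1$ on $\{\Phi\leq c_2\}$. By Cartan's Theorem A, some finite-dimensional space of holomorphic sections generates $E$ over $\{\Phi\leq c_3\}$. For $f_k$ in this space, of norm at most $1/k$, consider
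\[
t_k=s_k'+\chi\,e^{kc_1/2}\,(f+f_k)\otimes e_k .
\]
On $\{\Phi<c_2\}$ this section is holomorphic. By Sard's theorem we can choose $f_k$ so that it is transverse to zero there. Its zero set is then complex in this region, hence symplectic. Outside $\{\Phi<(c_1+c_2)/2\}$ the added term is exponentially small in $C^1$, so $(**)$ applies. Hence, for large $k$, the set $X=t_k^{-1}(0)$ is a closed symplectic submanifold of $B$ of dimension $2n$.

On $\{\Phi\leq(c_0+c_1)/2\}$ we have
\[
\frac{t_k}{e^{kc_1/2}e_k}=f+f_k+O\bigl(e^{-k(c_1-c_0)/4}\bigr).
\]
By the Cauchy estimates, this converges to $f$ in $C^\infty$ near $\{\Phi\leq c_0\}$. So $R'=X\cap\{\Phi\leq c_0\}$ is a Stein domain, with symplectic form $i\partial\db\Phi|_{R'}$, that converges to $R$ in $C^\infty$. By Gray's theorem, $\partial R'$ is contactomorphic to $\partial R$ by a map close to the identity.

Thus $X\setminus\Int R'$ is a cap of $\partial R$. It maps to $X'$ through $B$, and on the boundary this map is homotopic to $g$. The homotopy extension property finishes the proof.
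\end{proof}

\section{Caps and retractions}\label{sec:caps}

\subsection{Symplectic retracts}

\begin{definition}
A space $K$ is a \emph{symplectic retract} if there are a closed symplectic manifold $X'$ and maps $K\to X'\to K$ whose composition is homotopic to the identity.
\end{definition}

\begin{lemma}\label{lem:cap}
Let $K$ be a symplectic retract and $(Y,\xi)$ a closed contact manifold of dimension $2n-1\geq3$. If $f\colon Y\to K$ satisfies $[Y,f]=0$ in $\MU_{2n-1}(K)$, then $f$ extends over a cap of $(Y,\xi)$.
\end{lemma}

\begin{proof}
By hypothesis, $f$ extends to a map $F\colon W\to K$, where $W$ is as in Proposition \ref{prop:split}. Split $W$ into $R_+$ and $R_-$. Apply Proposition \ref{prop:closing} to the composition $R_-\to K\to X'$, and then map back to $K$. We obtain a cap $C_-$ of $\Gamma$ and a map $C_-\to K$ that is homotopic to $F$ on $\Gamma$. Then $R_+\cup_\Gamma C_-$ is a cap of $Y$ over which $f$ extends.
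\end{proof}

\begin{proposition}\label{prop:retract}
Every finite complex is a symplectic retract.
\end{proposition}

The idea is to enlarge a Weinstein domain so that its boundary maps into the subcritical part. Lemma \ref{lem:cap} then applies by induction.

\begin{proof}
A finite complex is a retract of a closed manifold, namely the double of a regular neighborhood in a Euclidean space. A closed manifold is a retract of its cotangent disk bundle. It is therefore enough to treat Weinstein domains $V$, and we use induction on $\dim V=2j$. If $j=1$, then $V$ is a retract of its double, which is a closed orientable surface.

Let $j\geq2$. Write $V$ as a subcritical domain with critical handles $D^j\times D^j$ attached. Let $\Delta_i=\{0\}\times D^j$ be their cocores, and let $K=V\setminus\bigcup\Delta_i$. This space retracts by deformation onto the subcritical domain. By Cieliebak's theorem and the induction hypothesis, $K$ is a symplectic retract.

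Each $\Delta_i$ is a Lagrangian disk with Legendrian boundary. Let $P$ be the complement of an open disk in the torus $\T^j$. Attach a copy of the cotangent disk bundle $D^j\times P$ of $P$ along each $\partial\Delta_i$, in the way that one attaches a critical handle (see \cite[Section 2]{EGL}). We obtain a Weinstein domain $V_0\supset V$ containing Lagrangian tori $T_i=\Delta_i\cup P$ in its interior. Each $T_i$ has a neighborhood $D^j\times\T^j$, given by the translation-invariant trivialization of $T^*\T^j$. Since $\Delta_i$ is contractible, we may assume that over $\Delta_i$ this product structure is that of the handle.

Choose maps $P\to\Delta_i$ that extend the identification of the boundaries. Their products with the identity of $D^j$ define a retraction $\rho\colon V_0\to V$ with $\rho^{-1}(\Delta_i)=T_i$. In particular, $\rho(\partial V_0)\subset K$.

We claim that $[\partial V_0,\rho]=0$ in $\MU_{2j-1}(K)$. Removing neighborhoods of the $T_i$ from $V_0$ gives a stably complex bordism over $K$ from $\partial V_0$ to copies of $S^{j-1}\times\T^j$. On each copy, $\rho$ is homotopic to a map that factors through $S^{j-1}$. The almost complex structure of $D^j\times\T^j$ is constant, so the stable complex structure on $S^{j-1}\times\T^j$ is a product. Its class is therefore a multiple of the class of a circle. That class lies in $\MU_1=0$, which proves the claim.

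By Lemma \ref{lem:cap}, the map $\rho|_{\partial V_0}$ extends to a map $C\to K\subset V$, where $C$ is a cap of $\partial V_0$. The closed symplectic manifold $V_0\cup C$ retracts onto $V$.
\end{proof}

\begin{theorem}\label{thm:caps}
Let $(Y,\xi)$ be a closed contact manifold of dimension $2n-1\geq3$ and let $f\colon Y\to K$ be a continuous map. Then $f$ extends over some cap of $(Y,\xi)$ if and only if $[Y,f]=0$ in $\MU_{2n-1}(K)$.
\end{theorem}

\begin{proof}
A cap over which $f$ extends is a null-bordism of $[Y,f]$. Conversely, let $F\colon W\to K$ be a null-bordism. The compact manifold $W$ is a symplectic retract by Proposition \ref{prop:retract}, and the inclusion $Y\to W$ is null-bordant. By Lemma \ref{lem:cap}, this inclusion extends over a cap. Now compose with $F$.
\end{proof}

\subsection{Weak fillings}
Let $(V,\omega)$ be a compact symplectic manifold of dimension $2n$ with boundary $Y$, and write $\omega_Y=\omega|_Y$. Following \cite{MNW}, it is a \emph{weak filling} of a positive contact structure $\ker\alpha$ on $Y$ if
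\[
\alpha\wedge(\omega_Y+t\,d\alpha)^{n-1}>0\qquad\text{for all }t\geq0 .
\]
We allow $Y$ to be disconnected.

\begin{theorem}\label{thm:weak}
Every weak symplectic filling embeds symplectically in a closed symplectic manifold of the same dimension that retracts onto it.
\end{theorem}

\begin{proof}
For $n=1$, extend the area form to the double. Let $n\geq2$. By \cite[Lemma 2.6]{MNW}, we have $\omega=\omega_Y+d(t\alpha)$ on a collar $(-\varepsilon,0]\times Y$. By the filling condition, the same formula defines a symplectic form on $[0,\infty)\times Y$.

The forms $\omega_Y+t\,d\alpha$ on $\ker\alpha$ show that $V$ induces on $Y$ the stable complex structure of the contact structure. So the inclusion $Y\to V$ is null-bordant. By Theorem \ref{thm:caps}, it extends to a map $F\colon C\to V$ defined on a cap $(C,\omega_C)$.

After adding a piece of symplectization and rescaling, $\omega_C=d(t\alpha)$ on a collar $[1,1+\varepsilon)\times Y$ of $\partial C$. We may take $F$ to be smooth and equal to the projection to $Y$ on this collar. For large $T$, the form $T\omega_C+F^*\omega$ is symplectic on $C$, and it equals $\omega_Y+d(Tt\alpha)$ on the collar. It therefore glues to $V\cup([0,T]\times Y)$. The identity of $V$, the projection of $[0,T]\times Y$ to $Y$, and the map $F$ together define the retraction.
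\end{proof}

\section{Symplectic domination}\label{sec:dom}

\begin{proposition}\label{prop:degreeone}
Every closed connected stably complex manifold $M$ of dimension $2n\geq2$ receives a map of degree one from a closed connected symplectic manifold.
\end{proposition}

\begin{proof}
For $n=1$, use $M$ itself. For $n\geq2$, apply Proposition \ref{prop:split} with empty boundary. A closed manifold is not Liouville, so $R_+$ is non-empty.

The inclusion of $\Gamma$ in $R_-$ is null-bordant. By Theorem \ref{thm:caps}, it extends to a map $C\to R_-$, where $C$ is a cap of $\Gamma$. Together with the identity of $R_+$ and of the collar of $\Gamma$, this defines a map to $M$ from the closed symplectic manifold $R_+\cup_\Gamma C$. An interior point of $R_+$ has exactly one preimage, and near it the map is an orientation-preserving diffeomorphism. The component containing that preimage maps with degree one.
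\end{proof}

\begin{theorem}\label{thm:domination}
Let $n\geq 1$ and let $K$ be a path-connected space.
\begin{enumerate}
\item A class in $H_{2n}(K;\Z)$ is the image of the fundamental class of a closed connected symplectic manifold if and only if it lies in the image of $\mu$.
\item Every class in $\MU_{2n}(K)$ is represented by a closed, possibly disconnected, symplectic manifold.
\end{enumerate}
\end{theorem}

\begin{proof}
The condition in (1) is clearly necessary. Conversely, represent the class by a map $M\to K$ with $M$ closed and stably complex. Taking connected sums, we may assume that $M$ is connected. Now apply Proposition \ref{prop:degreeone}.

We prove (2) by induction on $n$, for all $K$ at once. It suffices to represent the class $[M]\in\MU_{2n}(M)$ of the identity map, for every closed connected stably complex $M$. Let $X\to M$ be given by Proposition \ref{prop:degreeone}. Then $[M]-[X]$ lies in the kernel of $\mu$. By Theorem \ref{thm:quillen},
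\[
[M]=[X]+\sum_l a_l\cdot x_l,\qquad a_l\in\MU_{2i_l},\quad x_l\in\MU_{2n-2i_l}(M),\quad i_l\geq1 .
\]
If $i_l<n$, then $x_l$ has a symplectic representative by induction. If $i_l=n$, then $x_l$ is an integer multiple of the class of a point, and we absorb that integer into $a_l$. Each $a_l$ has a projective representative by Theorem \ref{thm:milnor}. So $[M]$ is represented by the disjoint union of $X$ and products of closed symplectic manifolds.
\end{proof}

\begin{corollary}\label{cor:six}
A closed connected oriented six-manifold $M$ receives a map of degree one from a closed symplectic manifold if and only if $w_2(M)$ has an integral lift.
\end{corollary}

\begin{proof}
If $w_2(M)$ lifts, then $M$ is almost complex \cite{Wa} and Proposition \ref{prop:degreeone} applies. Conversely, let $f\colon X\to M$ have degree one, with $X$ symplectic. For $x\in H^4(M;\Z/2)$, Wu's formula gives
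\[
\langle w_2(X)\,f^*x,[X]\rangle=\langle Sq^2f^*x,[X]\rangle=\langle Sq^2x,[M]\rangle=\langle w_2(M)\,x,[M]\rangle .
\]
Hence $w_2(M)=f_!\,w_2(X)$, where $f_!$ is the Gysin map. This class is the reduction of $f_!\,c_1(X)$.
\end{proof}

\begin{remark}
Degree one is thus not always possible. It fails for $S^1\times SU(3)/SO(3)$, whose class $w_2$ has no integral lift. In general, Theorem \ref{thm:domination} shows that the degrees of maps from closed connected symplectic manifolds to a closed connected oriented $M^{2n}$ form a subgroup of $\Z$, namely the image of $\mu$ in $H_{2n}(M;\Z)$.
\end{remark}

\end{document}
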